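\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem,fullpage,hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}{Remark}

\newcommand{\Sf}{\mathbb{S}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\qq}{\mathbf{q}}
\newcommand{\xx}{\mathbf{x}}
\newcommand{\yy}{\mathbf{y}}
\newcommand{\ww}{\mathbf{w}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diam}{diam}

\title{On tessellations of random maps with capacities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Sample $k$ points in a Brownian surface, give each of them a capacity, and send the area measure to these points so that no capacity is exceeded and the total distance travelled is minimal. We determine the joint law of the masses received by the $k$ points, for all $k$ and all capacities. This law does not depend on the surface, orientable or not, and it is the one obtained when mass flows clockwise around a circle. When the capacities are too large to matter, it reduces to the Dirichlet law conjectured by Chapuy for Vorono\"i cells.

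The result is the limit of an exact formula for uniform maps with prescribed face degrees. That formula is in turn a special case of an identity in law for transport problems with an arbitrary supply or demand at each vertex.
\end{abstract}

\section{Introduction and results}

All our \emph{surfaces} are compact, connected and without boundary, and they may be nonorientable. A \emph{map} on a surface $\Sf$ is a finite multigraph drawn on $\Sf$ that cuts it into disks, the \emph{faces}, and is taken up to homeomorphism. It is \emph{rooted} by the choice of an oriented corner. We give the vertex set the graph distance $d$ and the uniform probability measure $\mu$. Let $\qq_n$ be uniform among the rooted bipartite maps on $\Sf$ with $n$ faces, all of degree four. As in~\cite{Chapuy}, a \emph{Brownian surface} of type $\Sf$ is any limit in distribution of $(\qq_n,n^{-1/4}d,\mu)$ along a subsequence, for the Gromov--Hausdorff--Prokhorov (GHP) topology. For orientable $\Sf$ the limit exists and is unique~\cite{LeGall,Miermont13,Bettinelli,BM}. For nonorientable $\Sf$ a Gromov--Hausdorff limit was announced in~\cite{CD}; we do not address existence here.

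Chapuy~\cite{Chapuy} considered the masses $Y_1,\dots,Y_k$ of the Vorono\"i cells of $k$ independent uniform points in an orientable Brownian surface. He showed that the identity $\EE[Y_1Y_2]=\frac16$ for $k=2$, taken in all genera, is equivalent to the Painlev\'e~I recurrence for the constants $t_g$ of map enumeration, and therefore holds. He also obtained $\EE[Y_1Y_2Y_3]=\frac1{60}$ for $k=3$. He conjectured that $(Y_1,\dots,Y_k)$ is always uniform on the simplex, and suggested that orientability plays no role. Guitter~\cite{Guitter} confirmed the case of two points on the sphere by a semi-rigorous computation. Addario-Berry, Angel, Chapuy, Fusy and Goldschmidt~\cite{ABACFG} proved the analogous statement for the continuum random tree and for one-face maps. Recently Sun~\cite{Sun} expressed a transform of the law on the sphere as a sum of integrals, without identifying the law.

The uniform law on the simplex is the law of the arcs cut by $k$ uniform points on a circle. We show that this coincidence between Brownian surfaces and the circle holds for a whole family of optimization problems, of which the Vorono\"i tessellation is the unconstrained member.

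We write $[k]=\{1,\dots,k\}$, and $y(A)=\sum_{i\in A}y_i$ for a vector $y$ and a set $A$. Let $(X,d,\mu)$ be a compact metric space with a probability measure. Fix \emph{sites} $s_1,\dots,s_k\in X$ and \emph{capacities} $c_1,\dots,c_k>0$ with $c([k])>1$. An \emph{allocation} is a decomposition $\mu=\mu_1+\dots+\mu_k$ into nonnegative measures whose \emph{loads} $y_i=\mu_i(X)$ satisfy $y_i\le c_i$. It is \emph{optimal} if it minimizes
\[
\sum_{i=1}^k\int d(x,s_i)\,\mu_i(dx).
\]
By duality (see~\cite{AHA} for the Euclidean setting), an optimal allocation is a Vorono\"i tessellation with delays, in the sense of Miermont~\cite{Miermont09}. The delays depend on the space: overloaded sites are delayed until their cells fit.

For a nonempty $I\subseteq[k]$, let $F_I$ be the set of $y\in\RR^k$ such that $y([k])=1$, $0<y_i<c_i$ for $i\in I$, and $y_j=c_j$ for $j\notin I$. Let $dy_I$ be the Lebesgue measure on $F_I$ in any $|I|-1$ of the coordinates indexed by $I$ (the counting measure if $|I|=1$). Define
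\begin{equation}\label{eq:lambda}
\lambda_c(dy)=\sum_{\emptyset\ne I\subseteq[k]}(|I|-1)!\;y(I)\;dy_I .
\end{equation}

\begin{thm}\label{thm:main}
Let $\Sf$ be any surface, let $k\ge2$, and let $c_1,\dots,c_k>0$ with $c([k])>1$. In both statements below the sites are independent with law $\mu$.
\begin{itemize}[itemsep=0pt,topsep=2pt]
\item[(i)] The load vector of an optimal allocation in $\qq_n$, however this allocation is chosen, converges in distribution to $\lambda_c$.
\item[(ii)] In any Brownian surface of type $\Sf$, almost surely all optimal allocations have the same load vector, and this vector has law $\lambda_c$.
\end{itemize}
\end{thm}

The measure $\lambda_c$ has a simple description (Remark~\ref{rem:circle}). Put the sites uniformly on a circle of length one, let the length measure flow clockwise, and let each site keep what it can and pass the rest on. The loads then have law $\lambda_c$. This is a continuous relative of the parking scheme of Konheim and Weiss~\cite{KW}. Here are three special cases of the theorem.
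\begin{itemize}[itemsep=0pt,topsep=2pt]
\item If all $c_i=1$, only $I=[k]$ contributes to~\eqref{eq:lambda}, and we obtain Chapuy's conjecture. Our proof does not use the $t_g$-recurrence, which thus follows through~\cite[Theorem~1]{Chapuy}.
\item If $r<k$ sites have capacity $1$ and the others have total capacity $\gamma<1$, then the latter are all full with probability $(1-\gamma)^r$.
\item If $c([k])=1+\varepsilon$ with $\varepsilon<\min_ic_i$, then all the unused capacity is at site $i$ with probability $c_i-\varepsilon$.
\end{itemize}
For $k=2$ the loads are determined by the Vorono\"i masses. For $k\ge3$ they are not: the excess of a full site is shared among its neighbours according to the geometry, and these may overflow in turn. So Theorem~\ref{thm:main} says more than the conjecture, already for three points on the sphere.

\smallskip
The theorem comes from an exact formula. Call a random map \emph{standard} if it is uniform among the rooted maps on a given surface with a given list of face degrees, or among those of them that are bipartite. Its number $N$ of vertices is fixed by Euler's formula. We number the vertices by $[N]$ uniformly at random. To break ties, we give the corners independent uniform \emph{marks} in $(0,1)$, and we let $\theta_v$ be the largest mark at the vertex $v$.

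\begin{thm}\label{thm:discrete}
In a standard random map, put a unit mass at each vertex. Take the vertices $1,\dots,k$ as sites, with integer capacities $c_i\ge1$ such that $c([k])>N$, and let the cost of sending a unit from $v$ to $i$ be $d(v,i)+\theta_i$. Almost surely all optimal allocations have the same load vector $Z$. It takes its values among the integer vectors $z$ with $1\le z_i\le c_i$ and $z([k])=N$, and for such $z$,
\begin{equation}\label{eq:discrete}
\PP(Z=z)=(|I|-1)!\;z(I)\;\frac{(N-k)!}{(N-k+|I|)!},\qquad\text{where } I=\{i:z_i<c_i\}.
\end{equation}
\end{thm}

There is no restriction on the genus or on the degrees. Consequently Theorem~\ref{thm:main} holds for every scaling limit of such maps in which bisectors have zero mass (Proposition~\ref{prop:transfer}).

To prove Theorem~\ref{thm:discrete} we generalize it further, by giving each vertex $v$ an arbitrary supply $b_v>0$ or capacity $-b_v>0$. Call a vector $b$ \emph{generic} if $b(A)\neq0$ for all nonempty $A$. Call $a\in\RR^N$ \emph{admissible} if $a_v\ge\theta_v$ for all $v$, and $|a_u-a_v|\le1$ for every edge $uv$. The edges with $|a_u-a_v|=1$ are \emph{tight}. The connected components of the graph formed by all the vertices and the tight edges are the \emph{basins} of $a$. A vertex with $a_v=\theta_v$ is an \emph{outlet}. A \emph{potential} is an admissible $a$ that maximizes $\sum_vb_va_v$. This is the dual of the problem of shipping all supplies at minimal cost: mass travels along tight edges, and capacity is left unused only at outlets.

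Let $o_b(D)$ be the number of orderings of a set $D$ in which all nonempty initial segments have positive $b$-sum, with $o_b(\emptyset)=1$. For $\rho\in C\subseteq[N]$ put
\[
w_b(C,\rho)=\one_{b(C)<0}\;o_b(C\setminus\{\rho\}).
\]
A \emph{pointed partition} of $[N]$ is a partition into blocks $C_1,\dots,C_r$, with a chosen $\rho_t\in C_t$ in each block.

\begin{thm}\label{thm:basins}
Let $b\in\RR^N$ be generic with $b([N])<0$. In a standard random map, almost surely the potential is unique and each of its basins contains exactly one outlet. The probability that the basins and outlets form a given pointed partition $\{(C_t,\rho_t)\}_{t\le r}$ is
\begin{equation}\label{eq:basins}
\frac{(r-1)!}{(N-1)!}\prod_{t=1}^r w_b(C_t,\rho_t).
\end{equation}
\end{thm}

We end this introduction with the method and its sources. We prescribe the values of the potential on the corners of the faces \emph{before} gluing them, and count the gluings for which these values are optimal. The count rests on one symmetry, Lemma~\ref{lemma:sym}, which we prove with block triangular Gaussian matrices. Tridiagonal matrices were related to labelled maps earlier, in~\cite{AAM,Buc}. The last step of the proof of Lemma~\ref{lemma:sym} is a form of the classical symmetry of the hypergeometric function ${}_2F_1$ of a matrix argument~\cite{James}. We then use Stanley's $P$-partitions and symmetric functions~\cite[Chapter~7]{Stanley}, together with an inclusion--exclusion of Brianchon--Gram type for the cone of a poset; see~\cite{BFLR} for related identities.

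\section{Proof of Theorem~\ref{thm:basins}}

\subsection{Preliminaries and notation}\label{sec:prel}

\noindent{\bf Gluings of polygons.}
Fix $F$ numbered polygons with the prescribed degrees, each with an orientation and a distinguished corner. A \emph{general gluing} pairs their sides, and chooses one of the two identifications for each pair. It is \emph{oriented} if paired sides are always identified in opposite directions. Let $\mathcal G$ be either the set of general gluings, or the set of oriented gluings, that produce a connected map with $N$ vertices (required to be bipartite, in the bipartite case). We treat the general and the oriented case together.

It is enough to prove Theorem~\ref{thm:basins} for a uniform element of $\mathcal G$. Indeed, given the map, the law of the pointed partition depends only on the underlying graph. Rooted maps have no nontrivial automorphism, so the graph of a standard map on $\Sf$ has the same law as that of a uniform general gluing in $\mathcal G$ producing $\Sf$. By reflecting polygons other than the first, the general gluings with an orientable result are in $2^{F-1}$-to-one correspondence with the oriented gluings, and the graph is preserved. This settles orientable surfaces. Since $N$ fixes the Euler characteristic, the other general gluings all produce the same nonorientable surface, and for it the result follows by subtraction.

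The marks are attached to the corners of the polygons, and we assume that they are distinct.

\smallskip
\noindent{\bf Optimality.}
A \emph{rooted poset} is a finite poset $P$ with a distinguished minimal element $\rho$. An \emph{up-set} is a subset closed under going up, and a \emph{down-set} is the complement of an up-set. Given weights $b$ on $P\setminus\{\rho\}$, we say that $b$ \emph{drains to $\rho$} if
\[
b(U)>0\ \text{ for all nonempty up-sets }U\not\ni\rho,\qquad
b(D)<0\ \text{ for all nonempty down-sets }D\not\ni\rho.
\]
This forces $P$ to be connected, because a component avoiding $\rho$ is both an up-set and a down-set.

Each basin of an admissible vector $a$ is a poset, generated by the relations $u>v$ for the edges $uv$ with $a_u=a_v+1$. The values of $a$ on a basin differ by integers, and the $\theta_v\in(0,1)$ are distinct, so a basin has at most one outlet. An outlet is minimal, since $a>0$ everywhere.

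\begin{lemma}\label{lemma:opt}
Let $b$ be generic with $b([N])<0$. In a connected map the potential exists and is unique. An admissible $a$ is the potential if and only if each of its basins $C$ has an outlet $\rho$, satisfies $b(C)<0$, and is such that $b$ drains to $\rho$ in $C$.
\end{lemma}
\begin{proof}
The admissible vectors form a closed set containing $(1,\dots,1)$. On this set $\min a>0$ and $\max a-\min a\le N$, so the objective tends to $-\infty$ at infinity, and a maximizer exists.

Let $C$ be a basin of a maximizer. We keep admissibility if we slightly raise $a$ on a down-set of $C$, or slightly lower it on an up-set containing no outlet. By genericity, nonempty sets of the first kind have negative weight, and those of the second kind have positive weight. Applied to $C$ itself, this shows that $b(C)<0$ and that $C$ has an outlet. Hence the conditions are necessary.

Conversely, assume that $a$ satisfies them, let $a'$ be admissible, and put $\delta=a'-a$. On a basin $C$ we have $\delta_\rho\ge0$, and $\delta_u\le\delta_v$ whenever $u>v$. Taking level sets inside $C$,
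\[
\sum_{v\in C}b_v\delta_v=b(C)\,\delta_\rho+\int_0^\infty\Big(b(\{\delta>\delta_\rho+t\})-b(\{\delta<\delta_\rho-t\})\Big)dt .
\]
The first level set is a down-set, the second is an up-set, and neither contains $\rho$. So the sum is negative unless $\delta=0$ on $C$, and $a$ is the only maximizer.
\end{proof}

\noindent{\bf Cyclic orders.}
Formula~\eqref{eq:basins} is a probability distribution because of the following classical ladder decomposition.

\begin{lemma}\label{lemma:cycle}
Let $b$ be generic with $b([N])<0$. Every cyclic order on $[N]$ can be cut in exactly one way into arcs that have negative sum and whose proper nonempty initial segments have positive sum. If the cyclic order is uniform and each arc is pointed at its last element, the resulting pointed partition has law~\eqref{eq:basins}.
\end{lemma}
\begin{proof}
Unroll the cyclic order, and let $(S_j)_{j\in\mathbb Z}$ be the partial sums of $b$. They tend to $\mp\infty$ as $j\to\pm\infty$. The $j$ such that $S_j<S_i$ for all $i<j$ form a nonempty $N$-periodic set. By genericity, cutting at these positions gives arcs as required. Conversely, in any valid cutting the ends of the arcs are exactly these positions. Finally, among the $(N-1)!$ cyclic orders, $(r-1)!\prod_tw_b(C_t,\rho_t)$ give a prescribed pointed partition.
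\end{proof}

\noindent{\bf Systems.}
A \emph{system} is a finite multigraph that is a disjoint union of cycles and isolated points. We call its nodes \emph{corners} and its edges \emph{sides}. Each corner has a \emph{height} in $\{0,1,2,\dots\}$, and the heights of the two ends of a side differ by one. In the oriented case the cycles are directed, so that each side ascends or descends.

A \emph{gluing} $\pi$ of a system is a perfect matching of the sides in which matched sides join the same two heights; in the oriented case one of them must ascend and the other descend. Identifying matched sides, upper end with upper end, gives a graph that may be disconnected. Its vertices form a poset $P(\pi)$, in which the upper end of each edge is above the lower end. If the system is \emph{rooted} at a corner of height $0$, then $P(\pi)$ is a rooted poset.

Systems arise by the following \emph{restriction}. Start from polygons, or from a system. Let $K$ be a set of corners with heights, and declare \emph{free} some sides joining corners of $K$ of consecutive heights. Suppose that all other sides with an end in $K$ have already been glued, and that this identifies corners of $K$ only with corners of $K$ of the same height. A non-isolated corner carries two ends of sides, and gluing matches such ends in pairs. So a class of identified corners carries either no end of a free side, or exactly two; in the oriented case one is incoming and the other outgoing. The classes and the free sides therefore form a system. Its gluings are precisely the height-preserving ways of gluing the free sides.

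\subsection{The counting lemma, frames, and proof of Theorem~\ref{thm:basins}}\label{sec:frames}

For a rooted system $\Sigma$, let $\alpha(\Sigma,m)$ be the number of gluings with $m$ vertices in which the root is the only minimal element. The next lemma is the heart of the paper. It is proved in Sections~\ref{sec:sym} and~\ref{sec:count}.

\begin{lemma}\label{lemma:count}
Let $\Sigma$ be a rooted system, and let $b$ be a generic vector indexed by a set $D$ of size $m-1$. Consider the pairs formed by a gluing of $\Sigma$ with $m$ vertices and a numbering of its non-root vertices by $D$, such that $b$ drains to the root. Their number is $\alpha(\Sigma,m)\,o_b(D)$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:basins}]
The first assertion follows from Lemma~\ref{lemma:opt}. We prove~\eqref{eq:basins} in two steps.

\smallskip
\emph{Step 1: the dependence on $b$.} Fix the marks $\xi(\kappa)$ of the corners $\kappa$. An \emph{$r$-frame} consists of:
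\begin{itemize}[itemsep=0pt,topsep=2pt]
\item[(F1)] distinct corners $\kappa_1,\dots,\kappa_r$ of the polygons;
\item[(F2)] a real function $\ell$ on the corners, varying by at most one along each side, with $\ell=\xi$ at $\kappa_1,\dots,\kappa_r$ and $\ell>\xi$ elsewhere, and such that each $\ell(\kappa)$ is congruent modulo $1$ to some $\xi(\kappa_t)$;
\item[(F3)] a gluing of the \emph{slack} sides, those along which $\ell$ varies by less than one, that identifies only corners with the same value of $\ell$ (an oriented gluing, in the oriented case).
\end{itemize}
In (F2) the index $t$ is unique. We call it the \emph{type} of $\kappa$, and we call $\lfloor\ell(\kappa)\rfloor$ the height of $\kappa$. A side that is not slack joins two corners of the same type. Restriction to the corners of type $t$, with these sides free, gives a system $\Sigma_t$ rooted at the class of $\kappa_t$.

To complete (F3) into a gluing of all sides that preserves $\ell$ is the same as to choose a gluing $\pi_t$ of each $\Sigma_t$. The function $\ell$ then defines an admissible vector on the vertices, whose outlets are the $r$ roots. Suppose that all the posets $P(\pi_t)$ are connected, so that they are the basins. Then the map is connected if and only if the slack sides connect the $r$ types. It is bipartite if and only if there are signs $\epsilon_1,\dots,\epsilon_r$ such that $\epsilon_{\rm type}(-1)^{\rm height}$ changes along every slack side. Both conditions depend on the frame alone. Call the frame \emph{good} if it satisfies the first one, and also the second one in the bipartite case.

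Fix a pointed partition $(C_t,\rho_t)_{t\le r}$ with all $b(C_t)<0$. Consider an element of $\mathcal G$, with numbered vertices, that gives this pointed partition. It defines a good frame: $\ell$ is the potential, and $\kappa_t$ is the corner of $\rho_t$ with the largest mark. By Lemma~\ref{lemma:opt}, such numbered gluings are in bijection with the following data: a good $r$-frame and, for each $t$, a gluing of $\Sigma_t$ with $|C_t|$ vertices, together with a numbering of its non-root vertices by $C_t\setminus\{\rho_t\}$ for which $b$ drains to the root. By Lemma~\ref{lemma:count} their number is
\begin{equation}\label{eq:frames}
\prod_{t=1}^rw_b(C_t,\rho_t)\ \sum_{\text{good $r$-frames}}\ \prod_{t=1}^r\alpha(\Sigma_t,|C_t|).
\end{equation}
The sum is finite, as only frames with heights less than $N$ contribute. The formula also holds if some $b(C_t)>0$, when it gives zero. Now average over the marks and divide by $N!\,|\mathcal G|$. The probability of the pointed partition takes the form
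\[
\Gamma_r(|C_1|,\dots,|C_r|)\prod_{t=1}^rw_b(C_t,\rho_t),
\]
where $\Gamma_r$ is symmetric in its arguments and does not depend on $b$.

\smallskip
\emph{Step 2: the total mass determines $\Gamma_r$.} Put $\Gamma'_r=\Gamma_r-(r-1)!/(N-1)!$. By Step 1 and Lemma~\ref{lemma:cycle}, for every generic $b$ with negative sum,
\begin{equation}\label{eq:zero}
\sum_{\text{pointed partitions}}\Gamma'_r(|C_1|,\dots,|C_r|)\prod_{t=1}^rw_b(C_t,\rho_t)=1-1=0 .
\end{equation}
Let $1\le k\le N$, and assume by induction that $\Gamma'_r=0$ for all $r<k$. Let $z_1,\dots,z_k$ be positive integers with sum $N$. Take $b_i=-z_i+\frac1{k+1}$ for $i\le k$, and $b_v=1$ for $v>k$. This vector is generic and has negative sum.

If $w_b(C,\rho)\neq0$, then $b(C)<0\le b(C\setminus\{\rho\})$, so $b_\rho<0$ and $\rho\le k$. Hence the only terms left in~\eqref{eq:zero} have $r=k$ and, after reindexing, $\rho_i=i$. The condition $b(C_i)<0$ now reads $|C_i|\le z_i$, which forces $|C_i|=z_i$ for all $i$. Since $w_b(C_i,i)=(z_i-1)!$, equation~\eqref{eq:zero} becomes $(N-k)!\,\Gamma'_k(z_1,\dots,z_k)=0$. This completes the induction.
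\end{proof}

\subsection{Remaining proofs, I: a symmetry for up-sets}\label{sec:sym}

\begin{lemma}\label{lemma:sym}
For every system, the polynomial
\[
T(p,q)=\sum_{\pi}\ \sum_{U\text{ up-set of }P(\pi)}p^{|U|}\,q^{|P(\pi)\setminus U|}
\]
is symmetric in $p$ and $q$.
\end{lemma}
\begin{proof}
We may assume that $p$ and $q$ are positive integers. We work over $\RR$ with $\beta=1$ in the general case, and over $\mathbb C$ with $\beta=2$ in the oriented case. A standard Gaussian has density proportional to $e^{-\beta|z|^2/2}$, and ``unitary'' means orthogonal when $\beta=1$.

Let $H$ be the largest height. Let $B_1,\dots,B_H$ be square matrices of size $p+q$ with independent standard Gaussian entries, except that $(B_h)_{ij}=0$ when $j\le p<i$. Thus each $B_h$ preserves the span $E$ of the first $p$ basis vectors. Go around a cycle of the system, composing $B_h$ for each step from height $h-1$ to height $h$ and $B_h^*$ for each step from $h$ to $h-1$, and take the trace. Let $\tau(B_1,\dots,B_H)$ be the product of these traces, times a factor $p+q$ for each isolated corner.

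Expanding the traces puts an index in $[p+q]$ at each corner. A side with upper index $i$ and lower index $j$ contributes $(B_h)_{ij}$ or its conjugate. By Wick's formula, $\EE\tau$ counts the gluings with an index at each vertex such that no edge has lower index $\le p$ and upper index $>p$. This condition says that the vertices of index $\le p$ form an up-set. Hence $\EE\tau=T(p,q)$.

Let $O_0,\dots,O_H$ be independent Haar unitary matrices, and put $A_h=O_hB_hO_{h-1}^{-1}$. Then $\tau(A_1,\dots,A_H)=\tau(B_1,\dots,B_H)$. It is therefore enough to show that the law of $(A_1,\dots,A_H)$ is symmetric in $p$ and $q$. We compute its density with respect to $\mathcal N^{\otimes H}$, where $\mathcal N$ is the law of a full standard Gaussian matrix of size $p+q$.

If a subspace $L$ is spanned by the $p$ orthonormal columns of a matrix $Q$, put $\vol(A|L)=\det(Q^*A^*AQ)^{1/2}$. We have $\vol(A'A|L)=\vol(A'|AL)\vol(A|L)$ when $A$ is injective on $L$.

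We claim that $O_hB_h$ has a density proportional to $\vol(\,\cdot\,|E)^{-\beta q}$ with respect to $\mathcal N$. Under both laws, the last $q$ columns are standard Gaussian and independent of the first $p$. Under both laws, the distribution of the first $p$ columns is invariant by left unitary multiplication, so it is determined by that of their Gram matrix $W$. This is a $p\times p$ Wishart matrix, with $m=p$ degrees of freedom for $O_hB_h$ and $m=p+q$ under $\mathcal N$. For $m\ge p$ the Wishart density is proportional to $\det(W)^{\beta(m-p+1)/2-1}e^{-\beta\tr W/2}$, see~\cite{James}. The ratio of the two densities is proportional to $\det(W)^{-\beta q/2}$, as claimed.

Let $L_h=O_hE$. Almost surely $L_h=A_hL_{h-1}$. By the claim, given $O_0,\dots,O_{h-1}$ and $B_1,\dots,B_{h-1}$, the density of $A_h$ is a constant times $\vol(\,\cdot\,|L_{h-1})^{-\beta q}$. Multiplying these densities and averaging over $L_0$, we find that the density of $(A_1,\dots,A_H)$ is proportional to
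\[
\EE_{L_0}\big[\vol(\Pi|L_0)^{-\beta q}\big],\qquad \Pi=A_H\cdots A_1 .
\]
Let $Q$ consist of the first $p$ columns of $O_0$, and let $G$ be an independent standard Gaussian matrix of size $p\times q$. For a fixed invertible $\Pi$, a Gaussian integration over $G$ shows that the last expectation equals
\[
\EE_{Q,G}\Big[\exp\Big(\tfrac\beta2\tr\big((\mathrm{Id}-\Pi^*\Pi)\,QGG^*Q^*\big)\Big)\Big].
\]
The law of $QGG^*Q^*$ is invariant by unitary conjugation. Its nonzero eigenvalues are those of $GG^*$, which are also those of $G^*G$. So this law is unchanged when $p$ and $q$ are exchanged. The probability densities obtained for $(p,q)$ and for $(q,p)$ are thus proportional, and hence equal.
\end{proof}

\subsection{Remaining proofs, II: Lemma~\ref{lemma:count}}\label{sec:count}

A \emph{colouring} of a poset is a map $f$ to some $[r]$ such that $f(u)\le f(v)$ whenever $u>v$. Its weight is $\prod_vt_{f(v)}$. For a rooted poset $(P,\rho)$ and $0\le i\le r$, let
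\[
\Phi_P(t_1,\dots,t_i\,;\,t_{i+1},\dots,t_r)
\]
be the total weight of the colourings of $P\setminus\{\rho\}$ by $[r]$ such that $f(u)\le i$ for all $u>\rho$. Setting a variable to zero amounts to deleting it. Since $\rho$ is minimal, for $i\ge1$ the colourings of $P$ with $f(\rho)=i$ have total weight $t_i\,\Phi_P(t_1,\dots,t_i;t_{i+1},\dots,t_r)$.

For $j\ge0$ and an integer partition $\lambda$, let $P_{j,\lambda}$ be the disjoint union of a chain with $j+1$ elements, rooted at its minimum, and of chains of sizes $\lambda_1,\lambda_2,\dots$ In terms of complete symmetric functions,
\[
\Phi_{P_{j,\lambda}}(\xx;\yy)=h_j(\xx)\,h_\lambda(\xx,\yy).
\]
We first show that, as far as $\Phi$ can tell, the sum of all gluings is a combination of these posets.

\begin{lemma}\label{lemma:chains}
For a rooted system, let $\Phi=\sum_\pi\Phi_{P(\pi)}$, the sum being over the gluings with $m$ vertices. There are rational numbers $\gamma_{j,\lambda}$ such that $\Phi=\sum_{j+|\lambda|=m-1}\gamma_{j,\lambda}\,\Phi_{P_{j,\lambda}}$.
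\end{lemma}
\begin{proof}
Let $W_i=t_i\,\Phi(t_1,\dots,t_i;t_{i+1},\dots,t_r)$. It is the total weight of the coloured gluings with $m$ vertices whose root has colour $i$. Fix $1\le j<r$. We claim that
\begin{equation}\label{eq:swap}
W_j+W_{j+1},\text{ and each }W_i\text{ with }i\notin\{j,j+1\},\text{ are symmetric in }t_j,t_{j+1}.
\end{equation}
In a coloured gluing, let $K$ be the set of corners of colour $j$ or $j+1$, and call free the sides with both ends in $K$. Record the set $K$, the colours of the other corners, and the matching of the non-free sides. The record determines a system by restriction. On a non-free edge, the colouring condition does not distinguish $j$ from $j+1$. So the coloured gluings with a given record correspond to the gluings of the restricted system equipped with an up-set, namely the set of vertices of colour $j$. Their total weight is a monomial in the other variables times $T(t_j,t_{j+1})$, which is symmetric by Lemma~\ref{lemma:sym}. The record also tells whether the root is in $K$, and gives its colour if it is not. Summing over records and keeping the terms of degree $m$ proves~\eqref{eq:swap}.

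By the second part of~\eqref{eq:swap}, $\Phi(\xx,s;\yy)$ is symmetric in $\xx$ and symmetric in $\yy$. Setting $s=0$, the same holds for $\Phi(\xx;\yy)$. We may therefore take $\xx$ and $\yy$ infinite, and view $\Phi$ as a polynomial in their power sums. The power sums of $\xx$ are those of $(\xx,\yy)$ minus those of $\yy$. So we can write $\Phi(\xx;\yy)=\Psi(\xx,\yy\,;\yy)$, where $\Psi(\ww;\yy)$ is a symmetric function in each of its two alphabets.

The first part of~\eqref{eq:swap} says that $s\,\Phi(\xx,s;t,\yy)+t\,\Phi(\xx,s,t;\yy)$ is symmetric in $s$ and $t$. With $\ww=(\xx,s,t,\yy)$ this reads
\[
s\,\Psi(\ww;t,\yy)+t\,\Psi(\ww;\yy)=t\,\Psi(\ww;s,\yy)+s\,\Psi(\ww;\yy).
\]
Since $\xx$ is infinite, the power sums of $\ww$ are algebraically independent over the ring generated by $s$, $t$ and the symmetric functions of $\yy$. The identity thus holds with $\ww$ an independent alphabet, and it shows that $\Psi(\ww;t,\yy)$ has degree at most one in $t$. A symmetric function of degree at most one in each variable is a linear combination of the elementary functions $e_j$. Hence $\Phi(\xx;\yy)=\sum_jg_j(\xx,\yy)\,e_j(\yy)$ for some symmetric functions $g_j$. To conclude, we substitute
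\[
e_j(\yy)=\sum_{i=0}^j(-1)^ih_i(\xx)\,e_{j-i}(\xx,\yy)
\]
and expand the symmetric functions of $(\xx,\yy)$ in the basis $h_\lambda$.
\end{proof}

\begin{lemma}\label{lemma:linear}
Let $b$ be a generic vector indexed by a set $D$ of size $m-1$. There is a linear form $\mathcal L_b$ such that, for every rooted poset $(P,\rho)$ of size $m$, the number of numberings of $P\setminus\{\rho\}$ by $D$ for which $b$ drains to $\rho$ is $\mathcal L_b(\Phi_P)$.
\end{lemma}
\begin{proof}
Give $\rho$ the weight $-b(D)$. The total weight is then zero, and every proper nonempty subset has nonzero weight. Fix a numbering, and let $\mathcal U$ be the family of up-sets of negative weight. Then $b$ drains to $\rho$ if and only if $\mathcal U$ is empty. We claim that
\begin{equation}\label{eq:IE}
\one_{\mathcal U=\emptyset}=\sum_{r\ge1}(-1)^{r-1}\,\#\{U_1\subsetneq\dots\subsetneq U_{r-1}\text{ in }\mathcal U\}.
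\end{equation}
This is clear if $\mathcal U=\emptyset$. Otherwise, for $U\in\mathcal U$, let $\sigma(U)$ be the contribution of the chains with largest element $U$. Removing this element gives $\sum_{U'\in\mathcal U,\,U'\subseteq U}\sigma(U')=-1$. Let $U^*$ be an up-set of minimal weight. If $U\in\mathcal U$, then $U\cap U^*\in\mathcal U$, because
\[
b(U\cap U^*)=b(U)+b(U^*)-b(U\cup U^*)\le b(U).
\]
Subtracting the relations for $U$ and $U\cap U^*$, we see that the sum of $\sigma(U')$ over the $U'\subseteq U$ with $U'\not\subseteq U^*$ vanishes. By induction on $|U|$, $\sigma(U)=0$ whenever $U\not\subseteq U^*$. The right side of~\eqref{eq:IE} is therefore $1+\sum_{U\in\mathcal U,\,U\subseteq U^*}\sigma(U)=0$, as claimed.

Now sum~\eqref{eq:IE} over the numberings. A chain of $r-1$ proper nonempty up-sets is the same as a surjective colouring by $[r]$, through $U_i=f^{-1}([i])$. Together with a numbering, it gives an ordered partition $(A_1,\dots,A_r)$ of $D\cup\{\rho\}$ into colour classes. The chain lies in $\mathcal U$ exactly when $b(A_1\cup\dots\cup A_l)<0$ for all $1\le l<r$, a condition that does not involve $P$. If $\rho\in A_i$ and $m_l=|A_l\cap D|$, the number of pairs of a colouring and a numbering that give this ordered partition is
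\[
m_1!\cdots m_r!\;[t_1^{m_1}\cdots t_r^{m_r}]\ \Phi_P(t_1,\dots,t_i;t_{i+1},\dots,t_r),
\]
which is linear in $\Phi_P$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lemma:count}]
By the last two lemmas, the required number is $\sum\gamma_{j,\lambda}\,\mathcal L_b(\Phi_{P_{j,\lambda}})$. If $\lambda\ne\emptyset$, the poset $P_{j,\lambda}$ is disconnected and its term vanishes. On a single chain, a numbering drains exactly when its segments starting from the top and avoiding the root have positive weight. So the number equals $\gamma_{m-1,\emptyset}\;o_b(D)$, with a coefficient that does not depend on $b$.

To identify this coefficient, take $b\equiv1$. Then $o_b(D)=(m-1)!$, and $b$ drains to the root if and only if the root is the only minimal element. Hence $\gamma_{m-1,\emptyset}=\alpha(\Sigma,m)$.
\end{proof}

\section{Sites with capacities (proof of Theorem~\ref{thm:discrete})}

Put $c_v=0$ for $v>k$, and define
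\[
b^\circ_v=1-c_v,\qquad b_v=b_v^\circ+\tfrac1{k+1}\one_{v\le k}.
\]
For a nonempty set $A$, we have $b(A)>0$ if $b^\circ(A)\ge0$, and $b(A)<0$ if $b^\circ(A)<0$. So $b$ is generic with negative sum. Let $a$ be its potential and $I$ the set of outlets. By Lemma~\ref{lemma:opt} an outlet has $b_\rho<0$, so $I\subseteq[k]$. Set $Z_v=c_v$ for $v\notin I$. For an outlet $\rho$ with basin $C$, set
\begin{equation}\label{eq:Z}
Z_\rho=1+b^\circ(C\setminus\{\rho\})=c_\rho+b^\circ(C).
\end{equation}
Then $1\le Z_\rho<c_\rho$ and $Z(C)=|C|$.

\begin{lemma}\label{lemma:loads}
Every optimal allocation has load vector $(Z_1,\dots,Z_k)$.
\end{lemma}
\begin{proof}
Every down-set $D$ of a basin $C$ satisfies $Z(D)\ge|D|$. If $\rho\notin D$, this is the inequality $b^\circ(D)\le0$. If $\rho\in D$, it follows from $b^\circ(C\setminus D)\ge0$ and $Z(C)=|C|$. By Hall's theorem we can assign to each vertex $v$ a site $\phi(v)$ weakly below it in its basin, using each site $i$ exactly $Z_i$ times. Then $d(v,\phi(v))=a_v-a_{\phi(v)}$.

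For all $v$ and $i$ we have $d(v,i)+\theta_i\ge a_v-(a_i-\theta_i)$. So the cost of an allocation with loads $z$ is at least
\[
\sum_va_v-\sum_iz_i(a_i-\theta_i)\ \ge\ \sum_va_v-\sum_ic_i(a_i-\theta_i),
\]
and $\phi$ attains this bound. An optimal allocation must attain it too. This forces $z_i=c_i$ for $i\notin I$. It also forces $d(v,i)=a_v-a_i$ whenever mass goes from $v$ to $i$. In that case a geodesic from $v$ to $i$ consists of tight edges, so no mass leaves its basin. Hence $z=Z$.
\end{proof}

The vector $Z$ is a function of the pointed partition. By Theorem~\ref{thm:basins} and Lemma~\ref{lemma:cycle}, we can compute its law from a uniform cyclic order. Fix $z$ as in Theorem~\ref{thm:discrete}, and let $I=\{i:z_i<c_i\}$, $r=|I|$ and $J=[k]\setminus I$.

To build a cyclic order with $Z=z$, we first choose a cyclic order $(i_1,\dots,i_r)$ on $I$, with $i_1=\min I$, in $(r-1)!$ ways. We then choose the words $u_1,\dots,u_r$ that precede $i_1,\dots,i_r$ in their arcs. Together they use each element of $[N]\setminus I$ once. By~\eqref{eq:Z}, the condition is that $u_t$ has nonnegative partial $b^\circ$-sums and total $z_{i_t}-1$.

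Let $*$ be a new letter of weight $+1$. Form the word $*u_1*u_2\cdots*u_r$, and replace by $*$ each of its $N-k$ letters that are not sites. The result is an arrangement of $N-|J|$ stars and of the letters of $J$. Its partial sums are positive and its total is $z(I)$. Each such arrangement is obtained exactly $(N-k)!$ times. Indeed, the only upward steps are the stars, so the factorization is recovered by cutting at the last visits to the levels $z_{i_1}$, $z_{i_1}+z_{i_2}$, and so on.

The cycle lemma~\cite{DM} states that a sequence of $N$ integers, each at most $1$ and with sum $s>0$, has exactly $s$ cyclic shifts whose partial sums are all positive. So there are $\frac{z(I)}N\cdot\frac{N!}{(N-|J|)!}$ arrangements, and
\[
\PP(Z=z)=\frac{(r-1)!\,(N-k)!}{(N-1)!}\cdot\frac{z(I)\,(N-1)!}{(N-k+r)!}.
\]
This is~\eqref{eq:discrete}, and Theorem~\ref{thm:discrete} is proved.

\smallskip
Now let $c$ be as in Theorem~\ref{thm:main}, and use the integer capacities $\lceil c_iN\rceil$. The right side of~\eqref{eq:discrete} is
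\[
(|I|-1)!\;\frac{z(I)}N\;N^{-(|I|-1)}\,\big(1+O(1/N)\big).
\]
For each $I$ we recognize a Riemann sum on $F_I$. Therefore $\lambda_c$ is a probability measure, and
\begin{equation}\label{eq:limit}
Z/N\longrightarrow\lambda_c\quad\text{in distribution, as }N\to\infty .
\end{equation}

\begin{rem}\label{rem:circle}
We can now justify the description of $\lambda_c$ given in the introduction. For sites on a circle, let $i^-$ be the site preceding $i$, and let $g_i$ be the mass of the arc $(i^-,i]$. The overflows of the clockwise flow satisfy $\omega_i=(\omega_{i^-}+g_i-c_i)_+$, and the loads are $\omega_{i^-}+g_i-\omega_i$. When the total capacity exceeds the total mass, some $\omega_j$ vanishes. It follows that $\omega_i$ is the largest sum of $g-c$ over a possibly empty run of consecutive sites ending at $i$. Thus the solution is unique, and continuous in $(g,c)$. For a cyclic order on $[N]$ with unit masses, it is given by the partial $b^\circ$-sums inside the arcs of Lemma~\ref{lemma:cycle}, and by $0$ at the outlets. The loads are then $Z$, and it remains to let $N\to\infty$ and use~\eqref{eq:limit}.
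\end{rem}

\section{The scaling limit (proof of Theorem~\ref{thm:main})}

The allocation problem depends only on the law $\nu$ of the vector $(d(x,s_i))_{i\le k}$ when $x$ has law $\mu$. For a compactly supported probability measure $\nu$ on $\RR^k$, we therefore call allocation a family of functions $f_1,\dots,f_k\ge0$ with sum $1$ and loads $\int f_i\,d\nu\le c_i$. Its cost is $\sum_i\int t_if_i(t)\,\nu(dt)$. Equivalently, an allocation is a probability measure on $\RR^k\times[k]$ with first marginal $\nu$ and second marginal at most $c$. Optimal allocations exist by compactness.

Call $\nu$ \emph{nondegenerate} if, for all $p\ge1$ and all distinct $i_0,\dots,i_p\in[k]$, the function
\[
\Delta(t^1,\dots,t^p)=\sum_{m=1}^p\big(t^m_{i_m}-t^m_{i_{m-1}}\big)
\]
is nonzero $\nu^{\otimes p}$-almost everywhere.

\begin{lemma}\label{lemma:cont}
(i) If $\nu$ is nondegenerate, all optimal allocations have the same load vector.

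(ii) Let $\nu_n\to\nu$ weakly, all being supported in a fixed cube, and let $c^n\to c$ with $c^n\ge c$. If $y^n$ is an optimal load vector for $(\nu_n,c^n)$ and $y^n\to y$, then $y$ is an optimal load vector for $(\nu,c)$.
\end{lemma}
\begin{proof}
(i) Let $f$ and $f'$ be optimal, with loads $y\ne y'$. Then $g=(f+f')/2$ is optimal. Join $i$ and $j$ by an edge if $\nu(g_ig_j>0)>0$. For a component $K$ of this graph, $\sum_{i\in K}g_i\in\{0,1\}$ almost everywhere, and so $y(K)=y'(K)$. Hence some component contains two indices at which $y$ and $y'$ differ. Join them by a simple path $i_0,\dots,i_p$. The loads of $g$ at $i_0$ and $i_p$ are strictly below capacity.

Choose $\delta>0$ such that all the sets $A_m=\{g_{i_{m-1}}\ge\delta,\ g_{i_m}\ge\delta\}$ have positive measure. Let $A'_m\subseteq A_m$ be arbitrary subsets of positive measure. For each $m$, move $\varepsilon\one_{A'_m}/\nu(A'_m)$ from $g_{i_{m-1}}$ to $g_{i_m}$. Only the loads at $i_0$ and $i_p$ change, so we get an allocation for all small $\varepsilon$ of either sign. The cost changes by $\varepsilon$ times the mean of $\Delta$ on $\prod_mA'_m$, so this mean is zero. As the $A'_m$ are arbitrary, $\Delta=0$ almost everywhere on $\prod_mA_m$, a contradiction.

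(ii) Along a subsequence, optimal allocations with loads $y^n$ converge weakly to an allocation for $(\nu,c)$ with loads $y$, and their costs converge. On the other hand, through an optimal coupling of $\nu$ and $\nu_n$, any allocation for $(\nu,c)$ gives one for $(\nu_n,c^n)$ with the same loads. The cost changes by at most the Wasserstein distance between $\nu$ and $\nu_n$, which tends to zero. So the limit allocation is optimal.
\end{proof}

\begin{prop}\label{prop:transfer}
Let $M_n$ be mixtures of standard random maps, and let $\sigma_n\to\infty$. Assume that
\begin{itemize}[itemsep=0pt,topsep=2pt]
\item[(a)] the sequence $\diam(M_n)/\sigma_n$ is tight;
\item[(b)] $\lim_{\varepsilon\to0}\limsup_n\PP\big(|d(x,s)-d(x,s')|\le\varepsilon\sigma_n\big)=0$, for independent uniform vertices $x,s,s'$ of $M_n$.
\end{itemize}
Then the conclusions of Theorem~\ref{thm:main} hold for $M_n$, and for every subsequential GHP limit of $(M_n,d/\sigma_n,\mu)$.
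\end{prop}

Both hypotheses hold as soon as the rescaled maps converge to a compact space in which $d(x,s)\neq d(x,s')$ almost surely. The continuum random tree is an example, plane trees being the one-face maps of the sphere.

\begin{proof}
By (b), the number $N_n$ of vertices tends to infinity in probability, and the sites are distinct with probability tending to one. Let $\nu_n$ be the law of $(d(x,s_i)/\sigma_n)_{i\le k}$ given the map and the sites, and let $Y_n$ be an optimal load vector for $(\nu_n,c)$. Let $\tilde\nu_n$ be the translate of $\nu_n$ by $(\theta_{s_i}/\sigma_n)_{i\le k}$, and let $\tilde Y_n$ be an optimal load vector for $\tilde\nu_n$ with the capacities $\lceil c_iN_n\rceil/N_n$. By Theorem~\ref{thm:discrete} and~\eqref{eq:limit}, $\tilde Y_n$ converges in distribution to $\lambda_c$.

By (a) and Skorokhod's theorem, every subsequence has a further subsequence along which we may assume that
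\[
\big(\nu_n,\ \tilde\nu_n,\ \diam(M_n)/\sigma_n,\ 1/N_n,\ Y_n,\ \tilde Y_n\big)\longrightarrow(\nu,\nu,R,0,Y,\tilde Y)
\]
almost surely, with $R<\infty$. By Lemma~\ref{lemma:cont}(ii), both $Y$ and $\tilde Y$ are optimal load vectors for $(\nu,c)$.

Let us show that $\nu$ is almost surely nondegenerate. Realize $\nu_n^{\otimes p}$ with independent uniform vertices $x_1,\dots,x_p$. The site $s_{i_0}$ enters $\Delta$ only through the term $-d(x_1,s_{i_0})/\sigma_n$. Conditioning on everything but $s_{i_0}$, and then using the Cauchy--Schwarz inequality, we get
\[
\EE\,\nu_n^{\otimes p}(|\Delta|<\varepsilon)\le\EE\sup_{t\in\RR}\mu\{s:|d(x,s)-t|<\varepsilon\sigma_n\}\le\PP\big(|d(x,s)-d(x,s')|\le2\varepsilon\sigma_n\big)^{1/2}.
\]
The set $\{|\Delta|<\varepsilon\}$ is open, so Fatou's lemma and (b) give $\EE\,\nu^{\otimes p}(\Delta=0)=0$.

By Lemma~\ref{lemma:cont}(i), $\nu$ has a unique optimal load vector $Y=\tilde Y$, whose law is $\lambda_c$. Since the subsequence was arbitrary, $Y_n$ converges in distribution to $\lambda_c$.

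Finally, GHP convergence implies the convergence in distribution of the matrix of distances between finitely many independent samples (see~\cite[Section~6]{Miermont09}). The laws of these matrices determine the measures $\EE\,\nu^{\otimes m}$, and hence the law of $\nu$. So, along a GHP convergent subsequence, $\nu$ is distributed as the measure associated with the limit space and its $k$ sites. This gives the statement about the limit.
\end{proof}

It remains to check (a) and (b) for the standard random maps $\qq_n$, with $\sigma_n=n^{1/4}$. Let $\chi$ be the Euler characteristic of $\Sf$, so that $\qq_n$ has $n+\chi$ vertices. We use three published facts, valid on every surface.
\begin{itemize}[itemsep=0pt,topsep=2pt]
\item[(Q1)] The number of rooted bipartite quadrangulations of $\Sf$ with $n$ faces, which is also the number of rooted maps on $\Sf$ with $n$ edges, is asymptotic to a positive constant times $n^{-5\chi/4}12^n$~\cite{BC}.
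\item[(Q2)] Let $\mathcal O_n(\Sf)$ be the set of rooted one-face maps on $\Sf$ with $n$ edges, with integer vertex labels that vary by at most one along edges, up to translation of the labels. There is a two-to-one correspondence from these quadrangulations, with a pointed vertex, onto $\mathcal O_n(\Sf)$. If the least label is set to $1$, then for each $j\ge1$ the number of vertices of label $j$ is the number of vertices at distance $j$ from the pointed vertex~\cite[Theorem~3.2]{CD}.
\item[(Q3)] The largest distance from a uniform vertex of $\qq_n$, divided by $n^{1/4}$, converges in distribution~\cite{CD}.
\end{itemize}
Hypothesis (a) follows from (Q3). Hypothesis (b) follows from the next lemma, whose proof adapts the idea of gluing three vertices of equal label from~\cite{Chapuy10}.

\begin{lemma}
There is a constant $C_\Sf$ such that, for all integers $K\ge0$, three independent uniform vertices of $\qq_n$ satisfy $\PP(|d(x,s)-d(x,s')|\le K)\le C_\Sf\,(K+1)\,n^{-1/4}$.
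\end{lemma}
\begin{proof}
Take an element of $\mathcal O_n(\Sf)$ and a set of three vertices with the same label. Go around the face from the root, and select the first corner of each of the three. These corners cut the tour into three arcs. Join them to a new vertex with the same label, by edges attached consistently with the direction of the tour. For one of the two cyclic orders at the new vertex, the three arcs are linked into a single face; choose that order. We obtain a rooted labelled one-face map with $n+3$ edges, on a surface of Euler characteristic $\chi-2$.

Each of the three new edges lies on a cycle. So the new vertex still has degree three after leaves have been pruned repeatedly. In the pruned map, $\sum_v(\deg v-2)=6-2\chi$ by Euler's formula, so at most $6-2\chi$ vertices have degree three. The new vertex determines the original map and the triple. The construction is therefore at most $(6-2\chi)$-to-one. By (Q1) and (Q2), a uniform element of $\mathcal O_n(\Sf)$ has on average $O(n^{5/2})$ triples of vertices with equal labels.

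Let $p_j$ be the proportion of vertices of $\qq_n$ at distance $j$ from $x$. Since $m^3\le27\binom m3+4m$ for all integers $m\ge0$, (Q2) gives $\EE\sum_jp_j^3=O(n^{-1/2})$. By the Cauchy--Schwarz inequality, the probability to be bounded is
\[
\EE\sum_{|i-j|\le K}p_ip_j\le(2K+1)\,\EE\sum_jp_j^2\le(2K+1)\Big(\EE\sum_jp_j^3\Big)^{1/2}.\qedhere
\]
\end{proof}

This completes the proof of Theorem~\ref{thm:main}.

\section{A comment on balanced transport}

The frames of Section~\ref{sec:frames} also record the values of the potential, which we have not used so far. They give the following result when supply and demand are equal.

\begin{prop}
Let $b^\circ\in\RR^N$ have sum zero, and nonzero sum on every proper nonempty subset. In a standard random map, let $a$ be the $1$-Lipschitz function with minimum $0$ that maximizes $\sum_vb^\circ_va_v$. The multiset of the values of $a$ at the corners has the same law as the multiset of the distances from the corners to a uniform vertex.
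\end{prop}
\begin{proof}
Let $b=b^\circ-\varepsilon(1,\dots,1)$, with $\varepsilon>0$ so small that $b$ and $b^\circ$ have the same sign on every proper nonempty subset. A set and its complement are never both negative, so the potential of $b$ has a single basin, in which $b^\circ$ also drains to the outlet. The computation in Lemma~\ref{lemma:opt} shows that this potential is, up to an additive constant, the only $1$-Lipschitz maximizer for $b^\circ$.

Fix the marks and a function $\ell$ on the corners. The numbered gluings with potential $\ell$ and outlet $\rho$ are counted by~\eqref{eq:frames} with $r=1$, the sum being restricted to the frames with this $\ell$. By Lemma~\ref{lemma:cycle}, $\sum_\rho w_b([N],\rho)=(N-1)!$. So the law of $\ell$ does not depend on $b^\circ$. For $b^\circ=(1-N,1,\dots,1)$, the maximizer $a$ is the distance to the vertex $1$.
\end{proof}

All our identities in law concern one vector $b$, or one vector of capacities, at a time. We do not know the joint law of the loads for several capacity vectors on the same Brownian surface. It would also be interesting to have a bijective proof of Lemma~\ref{lemma:sym}, the only step in the proof of Theorem~\ref{thm:basins} that uses random matrices.

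\end{document}
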